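\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator*{\E}{{\bf E}}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\col}{col}

\title{Entrywise $\ell_1$-Low Rank Approximation with a Factor\\ Sublinear in the Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

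\begin{document}
\maketitle

\begin{abstract}
Given an $n\times d$ matrix $A$, we seek a matrix of rank $k$ that is close to $A$ in the entrywise $\ell_1$-norm. Song, Woodruff and Zhong achieved approximation factor $\poly(k)\log d$ in $O(\nnz(A))+(n+d)\poly(k)$ time, and Mahankali and Woodruff later achieved $\poly(k)$ in polynomial time.

We achieve factor $O(k^{3/4})$, with output rank $k$, in $O(\nnz(A))+(n+d)\poly(k)$ time. If the output may have rank $(1+\eps)k$, the factor drops to $O(\sqrt{k/\eps})$ in the same time. If it may have rank $O(k^{7/2}/\eps^3)$, we obtain a $(1+\eps)$-approximation in time polynomial in all parameters. None of these factors or ranks depends on $n$ or $d$.

We also show that solutions of rank $\poly(k)$ in the column span of $A$ must lose a factor $\Omega(\sqrt k)$, and that factor $k^{1/2-\gamma}$ with output rank $k$ would solve the planted sparse vector problem in its conjectured hard regime. Whether $O(\sqrt k)$ is achievable with output rank $k$ remains open.
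\end{abstract}

\section{Introduction}

Low rank approximation in the Frobenius norm is solved by the singular value decomposition. That norm is sensitive to outliers, and a standard remedy is to measure the error by $\|C\|_1=\sum_{i,j}|C_{i,j}|$ instead. In the $\ell_1$-low rank approximation problem, the input is a matrix $A\in\R^{n\times d}$ and an integer $k\ge1$. An $\alpha$-approximation is a matrix $\wh A$ of rank at most $k$ with
\[
\|A-\wh A\|_1\le\alpha\cdot\OPT,\qquad\text{where}\quad \OPT=\min_{\rank(L)\le k}\|A-L\|_1 .
\]
A \emph{bicriteria} algorithm competes with the same $\OPT$ but may output a matrix of larger rank. Exact optimization is NP-hard \cite{gv18}. Bhattiprolu \cite{b26} recently ruled out polynomial time algorithms with factor $2^{\log^{1-\eps}n}$, unless NP has randomized quasipolynomial time algorithms.

Song, Woodruff and Zhong \cite{swz17} obtained factor $\poly(k)\log d$ in $O(\nnz(A))+(n+d)\poly(k)$ time, and factor $\wt O(k)$ in time exponential in $k$. Chierichetti et al.\ \cite{cgklpw17} gave algorithms based on column selection for all $\ell_p$ norms. Ban et al.\ \cite{bbbklw19} gave a $(1+\eps)$-approximation in $n^{\poly(k/\eps)}$ time for bounded integer matrices; see \cite{abh26} for even $p>2$. To our knowledge, the best guarantee in polynomial time with output rank $k$ is the $\poly(k)$ factor of Mahankali and Woodruff \cite{mw21}. Factors close to $\sqrt k$ were known in polynomial time only with an output rank that grows with $d$ \cite{mw21,wy23}. For $p=1$, known $(1+\eps)$-approximations, including bicriteria ones, take time exponential in $k$. This leaves a basic question: how small a factor is possible in polynomial time for every $k$?

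\subsection{Our Results}

Our main result is an $O(k^{3/4})$-approximation with output rank $k$, in the running time of \cite{swz17}. It holds for every real matrix and every $k$. More generally, for $0\le t\le k$ we achieve output rank $k+t$ and factor $O\big(k/\sqrt{t+\sqrt k}\big)$. Table~\ref{tab:results} compares this with earlier work.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\hline
Reference & Factor & Output rank & Time\\
\hline
\cite{swz17} & $\poly(k)\log d$ & $k$ & $O(\nnz(A))+(n+d)\poly(k)$\\
\cite{swz17} & $\wt O(k)$ & $k$ & $\poly(n)d^{\wt O(k)}2^{\wt O(k^2)}$\\
\cite{mw21} & $\poly(k)$ & $k$ & $\poly(nd)$\\
Theorem~\ref{thm:fast} & $O(k^{3/4})$ & $k$ & $O(\nnz(A))+(n+d)\poly(k)$\\
\hline
\cite{mw21} & $\wt O(k)$ & $\wt O(k^2)$ & $\poly(nd)$\\
\cite{mw21} & $O(\sqrt k\log^{3/2}k)$ & $O(k\log k\log d)$ & $\poly(nd)$\\
\cite{wy23} & $O(\sqrt{k\log\log k})$ & $O(k\log\log k\log^2d)$ & $\poly(nd)$\\
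Theorem~\ref{thm:fast} & $O(\sqrt{k/\eps})$ & $\lceil(1+\eps)k\rceil$ & $O(\nnz(A))+(n+d)\poly(k)$\\
\hline
\cite{mw21} & $1+\eps$ & $3k$ & $2^{\poly(k/\eps)}+\poly(nd)$\\
Theorem~\ref{thm:eps} & $1+\eps$ & $O(k^{7/2}/\eps^3)$ & $\poly(nd/\eps)$\\
\hline
\end{tabular}
\caption{Algorithms for $\ell_1$-low rank approximation. The three earlier algorithms in the middle block select actual columns of $A$; ours do not.}\label{tab:results}
\end{table}

\noindent{\bf Near-Optimal Error:} With output rank $\poly(k/\eps)$ we obtain a $(1+\eps)$-approximation in polynomial time. A result of this type, with a further $\log d$ factor in the rank, was known for $2<p<\infty$ \cite{wy23}.

\medskip
\noindent{\bf Lower Bounds:} The deterministic version of our main algorithm outputs a matrix in the column span of $A$. We show that such solutions must lose a factor $\Omega(\sqrt k)$, even with output rank $\poly(k)$. So at rank $2k$ our factor is optimal in this class, up to a constant. The corresponding bounds in \cite{swz17} are $k^{1/2-\gamma}$ for subset selection and $2-o(1)$ for the whole span. For unrestricted algorithms with output rank $k$, we give evidence from the planted sparse vector problem that factor $k^{1/2-\gamma}$ is out of reach.

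\medskip
\noindent{\bf What Remains Open:} The natural target is factor $O(\sqrt k)$ with output rank $k$. We neither prove nor refute it. We place the best exponent between $1/2$ and $3/4$, where the lower end is conditional.

\subsection{Technical Overview}

\noindent{\bf Reduction to a Sum of Distances:}
Write $A=L^*+E$ with $L^*$ optimal. The Lewis weights $w$ of the row space of $L^*$ define a weighted Euclidean norm that approximates the $\ell_1$-norm on that space within $\sqrt k$. Such comparisons also underlie \cite{swz17,mw21,wy23}. The weights are unknown, so we solve a convex program for weights $w$ and a matrix $X$ whose rows have weighted norm at most one, minimizing $\|A-AX\|_1$.

The solution may be unrelated to $L^*$, and this does no harm. For \emph{every} feasible $X$, the weighted row norms of $EX$ sum to at most $\OPT$. Thus $AX$ is within $\OPT$ of rank $k$ in a sum of Euclidean distances. We lose $O(\sqrt k)$ when passing from $A$ to $AX$, and $O(\sqrt k)$ when returning to the $\ell_1$-norm. These losses add instead of multiplying.

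\medskip
\noindent{\bf Reaching Rank $k$:}
For the sum of distances we use the semidefinite relaxation of \cite{lmtz15}; see also \cite{dtv11}. Pipage rounding \cite{as04} gives dimension $k+t$ and loses $\sqrt{k/t}$. We then remove the extra dimensions one at a time, using linear programs like those for finding sparse vectors \cite{sww12,dh14}. We show that when $c$ extra dimensions remain, one can be removed at cost $\OPT/\sqrt c$. The total loss is $\sqrt{k/t}+2\sqrt t$, which is $O(k^{1/4})$ for $t\approx\sqrt k$.

\medskip
\noindent{\bf Input Sparsity Time:}
Starting from the solution of \cite{swz17}, we apply sensitivity sampling \cite{ls10,fl11} to the columns and then to the rows. The sample must preserve the cost of all low-dimensional subspaces of $\R^n$, yet be much smaller than $n$. We use the median of a Cauchy sketch \cite{i06,bbbklw19}, in the analysis only, to describe each subspace by few parameters.

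\medskip
\noindent{\bf Near-Optimal Error:}
We repeatedly regress a random column of the residual onto the current subspace, and add a rescaled \emph{dual} solution to the subspace. This is related to the greedy method of \cite{brw21,wy23} for $p>2$. The dual solutions are mutually orthogonal in a suitable inner product, so few of them can correlate with a fixed low rank matrix.

\subsection{Main Theorems, an Algorithm, and a Roadmap}

\begin{algorithm}[ht]\caption{Approximation with output rank $k+t$}\label{alg:main}
\begin{algorithmic}[1]
\Procedure{RelaxRoundPeel}{$A,k,t$}\Comment{Theorem~\ref{thm:poly}}
\State Solve program \eqref{eq:first} for $(X,w)$. Set $W\gets\diag(w)$ and $B\gets AXW^{-1/2}$.
\State Set $t'\gets\max\{t,\lceil\sqrt k\rceil\}$.
\State Round program \eqref{eq:sdp} to a subspace $H$ of dimension at most $k+t'$.\Comment{Lemma~\ref{lem:round}}
\While{$\dim H>k+t$}
\State Find a unit vector $x\in H$ with small $\|Bx\|_1$. Set $H\gets H\cap x^\perp$.\Comment{Lemma~\ref{lem:peel}}
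\EndWhile
\State\Return $B\,\Pi_HW^{1/2}$, where $\Pi_H$ is the orthogonal projector onto $H$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Informal Version of Theorem~\ref{thm:fast}]
In $O(\nnz(A))+(n+d)\poly(k)$ time one can find, with probability $9/10$, a matrix of rank at most $k$ with error $O(k^{3/4})\OPT$, or a matrix of rank at most $\lceil(1+\eps)k\rceil$ with error $O(\sqrt{k/\eps})\OPT$.
\end{theorem}

\begin{theorem}[Informal Version of Theorem~\ref{thm:eps}]
In $\poly(nd/\eps)$ time one can find, with probability $9/10$, a matrix of rank $O(k^{7/2}/\eps^3)$ with error at most $(1+\eps)\OPT$.
\end{theorem}

\begin{theorem}[Informal Version of Theorem~\ref{thm:span} and Corollary~\ref{cor:planted}]
Solutions of rank $\poly(k)$ in the column span of $A$ have worst-case factor $\Omega(\sqrt k)$. If detecting a planted vector of sparsity $n^{1/2+\Omega(1)}$ in a random subspace of dimension $n/2$ is hard, then no polynomial time algorithm with output rank $k$ has factor $k^{1/2-\Omega(1)}$.
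\end{theorem}

\paragraph{Road map}
Sections~\ref{sec:notation} and~\ref{sec:prelim} fix notation and collect tools. Section~\ref{sec:alg} contains the algorithms. Section~\ref{sec:sample} proves the sampling lemma behind the input sparsity running time. Section~\ref{sec:hard} contains the lower bounds.

\appendix

\section{Notation}\label{sec:notation}

For a matrix $M$, we write $M^i$ for its $i$-th row, $M_j$ for its $j$-th column, $\col(M)$ for its column span, $\nnz(M)$ for its number of nonzero entries, and $\|M\|_2$ for its spectral norm. Let $\|M\|_{1,2}=\sum_i\|M^i\|_2$. The orthogonal projector onto a subspace $H$ is $\Pi_H$. We write $f\lesssim g$ for $f=O(g)$, and we take $0/0=0$.

For a subspace $F\subseteq\R^n$, let $\dist(a,F)=\min_{y\in F}\|a-y\|_1$ and $\cost_A(F)=\sum_j\dist(A_j,F)$. Linear programming duality gives
\begin{equation}\label{eq:dual}
\dist(a,F)=\max\{\langle g,a\rangle:\ g\perp F,\ \|g\|_\infty\le1\}.
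\end{equation}
The optimal rank-$k$ error for $M$ is $\OPT(M)$, and $\OPT=\OPT(A)$. We fix an optimal solution $L^*$ for $A$ and put $E=A-L^*$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lewis weights}

\begin{theorem}[\cite{l78}; see also \cite{cp15}]\label{thm:lewis}
Let $Z\subseteq\R^d$ be a subspace of dimension $r\ge1$. There are $w_1,\dots,w_d\ge0$ and unit vectors $\theta_1,\dots,\theta_d\in\R^r$ such that $\sum_jw_j\theta_j\theta_j^\top=I_r$ and $Z=\{(w_j\langle\theta_j,x\rangle)_{j\in[d]}:x\in\R^r\}$.
\end{theorem}

\begin{corollary}\label{cor:lewis}
For every subspace $Z\subseteq\R^d$ there is $w\in\R^d_{\ge0}$ with $\sum_jw_j=\dim Z$, such that each $z\in Z$ vanishes wherever $w$ does, and:
\begin{enumerate}
\item[\rm(I)] Some $X\in\R^{d\times d}$ satisfies $z^\top X=z^\top$ for all $z\in Z$, and $\sum_jX_{i,j}^2/w_j\le1$ for all $i$.
\item[\rm(II)] Every $z\in Z$ satisfies $\sum_jz_j^2/w_j\le\|z\|_1^2$.
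\end{enumerate}
\end{corollary}
\begin{proof}
The case $Z=\{0\}$ is trivial. Otherwise apply Theorem~\ref{thm:lewis}; taking traces gives $\sum_jw_j=r$. If $z_j=w_j\langle\theta_j,x\rangle$ for all $j$, then $\sum_jz_j\theta_j=x$. Put $X_{i,j}=w_j\langle\theta_i,\theta_j\rangle$. Then $(z^\top X)_j=w_j\langle x,\theta_j\rangle=z_j$, and $\sum_jX_{i,j}^2/w_j=\|\theta_i\|_2^2=1$. Finally, $\sum_jz_j^2/w_j=\|x\|_2^2\le\|z\|_1^2$.
\end{proof}

\subsection{Sketching and counting tools}

These facts are needed only for the input sparsity running time.

\begin{fact}[Theorem C.6 of \cite{swz17}]\label{fac:swz}
In $O(\nnz(A))+(n+d)\poly(k)$ time one can compute $U_0\in\R^{n\times k}$ and $V_0\in\R^{k\times d}$ such that, with probability $9/10$, $\|A-U_0V_0\|_1\le\poly(k)\log(n+d)\OPT$.
\end{fact}

\begin{fact}[Well-conditioned bases and regression \cite{sw11,mm13}; see Section B.3 and the proof of Theorem C.6 in \cite{swz17}]\label{fac:reg}
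Let $U\in\R^{n\times r}$.
\begin{enumerate}
\item[\rm(I)] In $n\poly(r)$ time one can compute $\mu\in\R^n_{\ge0}$ such that, with probability $0.999$, $\|\mu\|_1\le\poly(r)$ and $|y_i|\le\mu_i\|y\|_1$ for all $y\in\col(U)$ and $i\in[n]$.
\item[\rm(II)] In $O(\nnz(A))+(n+d)\poly(r)$ time one can compute $V$ such that, with probability $0.99$, $\|A-UV\|_1\lesssim\cost_A(\col(U))$.
\end{enumerate}
\end{fact}

\begin{fact}[Cauchy variables; Lemma 3 of \cite{cdmmmw13}]\label{fac:cauchy}
If $g$ has independent standard Cauchy entries and $y\ne0$, then $\langle g,y\rangle/\|y\|_1$ is standard Cauchy. If $\xi_1,\dots,\xi_m$ are standard Cauchy, possibly dependent, and $a_i\ge0$, then $\Pr[\sum_ia_i|\xi_i|>\tau\sum_ia_i]\lesssim\log(m\tau)/\tau$ for $\tau\ge2$.
\end{fact}

\begin{fact}[\cite{vc71}]\label{fac:vc}
For a family of sets of VC dimension $v$, with probability $1-\delta$, $O(v+\log(1/\delta))$ independent samples estimate the probability of every set in the family within $\pm1/10$.
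\end{fact}

\begin{fact}[\cite{w68,pr93}]\label{fac:warren}
Any $P\ge1$ real polynomials of degree at most $D\ge1$ in $v$ variables realize at most $(O(DP))^v$ sign patterns in $\{-,0,+\}^P$.
\end{fact}

\subsection{Convex programs and precision}

As in \cite{swz17}, we count arithmetic operations and treat the SVD as a polynomial time primitive. Our algorithms solve $\ell_1$-regression problems, their duals \eqref{eq:dual}, and the convex programs \eqref{eq:first} and \eqref{eq:sdp}. The first two can be solved to relative error $\delta$ in $\poly(nd,\log(1/\delta))$ time. The last two have feasible sets with inner radius $1/\poly(nd)$ and outer radius $\poly(nd)$. In the same time, the ellipsoid method \cite{gls88} finds feasible points for them with additive error $\delta\|A\|_1$.

The next lemma lets us assume $\|A\|_1\le\poly(nd)\OPT$, at the cost of a constant factor. Then $\delta=1/\poly(nd)$ suffices ($\delta=\eps/\poly(nd)$ in Theorem~\ref{thm:eps}), so we write all proofs for exact solutions.

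\begin{lemma}\label{lem:condition}
Let $\sigma>0$ be the $(k+1)$-st singular value of $A$. Form $\wt A$ by lowering every singular value above $\Lambda=(nd)^4\sigma$ to $\Lambda$. Then $\sigma\le\OPT(\wt A)\le2\OPT$. Moreover, from any $\wt L$ of rank $r\ge k$ one can compute $L$ of rank at most $r$ with $\|A-L\|_1\le\|\wt A-\wt L\|_1+\OPT$. If $\col(\wt L)\subseteq\col(A)$, then $\col(L)\subseteq\col(A)$.
\end{lemma}
\begin{proof}
Both $A$ and $\wt A$ have $(k+1)$-st singular value $\sigma$. So both optima are at least $\sigma$, and both rank-$k$ truncated SVDs have $\ell_1$ error at most $nd\sigma$. Hence we need only consider solutions with error at most $nd\sigma$.

Let $\{A_1,A_2\}=\{A,\wt A\}$ in either order, and let $L_1=A_1+\Delta$ with $\|\Delta\|_1\le nd\sigma$. In the common singular bases, $A_a=\diag(\Sigma_a,\Sigma')$ with $\Sigma_a\succeq\Lambda I$. Partition $\Delta$ in the same way. Each $\Sigma_a+\Delta_{11}$ has an inverse of spectral norm at most $2/\Lambda$. Obtain $L_2$ from $A_2+\Delta$ by adding
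\[
\Delta_{21}\big[(\Sigma_2+\Delta_{11})^{-1}-(\Sigma_1+\Delta_{11})^{-1}\big]\Delta_{12}
\]
to the lower right block. Then $L_1$ and $L_2$ have equal Schur complements, and so equal ranks. The added matrix has spectral norm at most $4(nd\sigma)^2/\Lambda$. As $nd\ge4$, its $\ell_1$-norm in the standard basis is at most $4(nd)^3\sigma^2/\Lambda\le\sigma$. Thus $\|A_2-L_2\|_1\le\|A_1-L_1\|_1+\sigma$. Using this in both directions proves the two error bounds. If $\col(L_1)\subseteq\col(A)$, then the rows of $\Delta$ that correspond to $\col(A)^\perp$ vanish, and so do those rows of the added matrix.
\end{proof}

If $\rank(A)\le k$, the polynomial time algorithms below simply return $A$.

\section{$\ell_1$-Low Rank Approximation}\label{sec:alg}

Sections~\ref{sec:reduce}--\ref{sec:peel} analyze the three steps of Algorithm~\ref{alg:main}, and Section~\ref{sec:poly} combines them. Section~\ref{sec:fast} reaches input sparsity time. Section~\ref{sec:eps} gives the $(1+\eps)$-approximation.

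\subsection{Reduction to a sum of distances}\label{sec:reduce}

Consider the following program in $X\in\R^{d\times d}$ and $w\in\R^d$:
\begin{equation}\label{eq:first}
\min\ \|A-AX\|_1\quad\text{s.t.}\quad \sum_{j}\frac{X_{i,j}^2}{w_j}\le1\ \ \forall i,\qquad w_j\ge\frac1d\ \ \forall j,\qquad \sum_jw_j\le k+1 .
\end{equation}
It is convex because $(x,w)\mapsto x^2/w$ is convex for $w>0$. Given an optimal solution, define
\[
W=\diag(w),\qquad\Theta=XW^{-1/2},\qquad B=A\Theta .
\]
Every row of $\Theta$ has Euclidean norm at most one.

\begin{lemma}\label{lem:reduce}
For every subspace $H\subseteq\R^d$,
\begin{equation}\label{eq:back}
\|A-B\Pi_HW^{1/2}\|_1\le(1+\sqrt{k+1})\OPT+\sqrt{k+1}\,\|B(I-\Pi_H)\|_{1,2}.
\end{equation}
Moreover, there are a subspace $K\subseteq\R^d$ of codimension at most $k$ and numbers $\nu_j\ge0$ with $\sum_j\nu_j=\OPT$, such that
\begin{enumerate}
\item[\rm(I)] $\|B\Pi_K\|_{1,2}\le\OPT$;
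\item[\rm(II)] $\|Bx\|_1\le\sum_j\nu_j|\Theta^jx|$ for all $x\in K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Corollary~\ref{cor:lewis}(I) to the row space of $L^*$, obtaining $w^*$ and $X^*$. After adding $1/d$ to each weight, this pair is feasible for \eqref{eq:first}. By Cauchy--Schwarz, each row of $X^*$ has $\ell_1$-norm at most $\sqrt{k+1}$. Since $L^*X^*=L^*$,
\[
\|A-AX\|_1\le\|A-AX^*\|_1=\|E-EX^*\|_1\le(1+\sqrt{k+1})\OPT .
\]
Cauchy--Schwarz also gives $\|MW^{1/2}\|_1\le\sqrt{k+1}\,\|M\|_{1,2}$ for every $M$. Now \eqref{eq:back} follows from
\[
A-B\Pi_HW^{1/2}=(A-AX)+B(I-\Pi_H)W^{1/2}.
\]

Let $K=\ker(L^*\Theta)$ and $\nu_j=\|E_j\|_1$. For $x\in K$ we have $Bx=E\Theta x=\sum_jE_j(\Theta^jx)$, which gives (II). For (I),
\[
\|B\Pi_K\|_{1,2}=\|E\Theta\Pi_K\|_{1,2}\le\sum_{i,j}|E_{i,j}|\,\|\Theta^j\Pi_K\|_2\le\OPT .\qedhere
\]
\end{proof}

\subsection{Rounding to dimension $k+t$}\label{sec:round}

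\begin{lemma}\label{lem:round}
For any integer $1\le t\le k$, one can find in polynomial time a subspace $H$ with $\dim H\le k+t$ and $\|B(I-\Pi_H)\|_{1,2}\le\sqrt{k/t}\,\OPT$.
\end{lemma}
\begin{proof}
Solve the convex program
\begin{equation}\label{eq:sdp}
\min\ \|BQ\|_{1,2}\quad\text{s.t.}\quad0\preceq Q\preceq I,\qquad\tr(I-Q)\le k .
\end{equation}
The projector $\Pi_K$ is feasible, so the value is at most $\OPT$ by Lemma~\ref{lem:reduce}(I). Write the solution as $Q=\sum_iq_iu_iu_i^\top$ with orthonormal $u_1,\dots,u_d$. Put
\[
\eta=t/k,\qquad\beta=\frac{1+\eta}{2\sqrt\eta}\le\sqrt{k/t},\qquad\rho_i=\min\{1,\beta^2q_i^2\}.
\]
For every $q$ we have $(1+\eta)(1-q)-(1-\beta^2q^2)=(\beta q-\sqrt\eta)^2\ge0$. Hence $1-\rho_i\le(1+\eta)(1-q_i)$, and summing gives $\sum_i(1-\rho_i)\le k+t$. The function
\[
\Phi(\rho)=\sum_{l=1}^n\Big(\sum_{i=1}^d\rho_i(B^lu_i)^2\Big)^{1/2}
\]
is concave and nondecreasing on $[0,1]^d$. At our point, $\Phi(\rho)\le\beta\|BQ\|_{1,2}\le\sqrt{k/t}\,\OPT$.

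Suppose two coordinates of $\rho$ are fractional. Varying them inside $[0,1]$ with their sum fixed traces out a segment. By concavity, $\Phi$ is no larger at one of the endpoints, and we move there. Each such move makes another coordinate integral. When at most one fractional coordinate is left, set it to zero.

The final vector $\rho\in\{0,1\}^d$ has at most $k+t$ zeros, because $k+t$ is an integer. Let $H$ be spanned by the $u_i$ with $\rho_i=0$. Then $\|B(I-\Pi_H)\|_{1,2}=\Phi(\rho)$, and $\Phi$ never increased.
\end{proof}

\subsection{Removing the extra dimensions}\label{sec:peel}

\begin{lemma}\label{lem:peel}
Given a subspace $H\subseteq\R^d$ of dimension $k+c$ with $c\ge1$, one can find in polynomial time a unit vector $x\in H$ with $\|Bx\|_1\le\OPT/\sqrt c$.
\end{lemma}
\begin{proof}
If $B$ has a nonzero kernel vector in $H$, normalize and return it. Otherwise, for each $j\in[d]$ for which it is feasible, solve the regression problem
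\[
\min\{\|Bx\|_1:\ x\in H,\ \Theta^jx=1\}.
\]
Normalize and return the best solution. Since $\|\Theta^j\|_2\le1$, every feasible $x$ has $\|x\|_2\ge1$, so normalizing does not increase $\|Bx\|_1$. It remains to show that one of these problems has value at most $\OPT/\sqrt c$.

The space $H\cap K$ has dimension at least $c$. Let $\phi(x)=\sum_j\nu_j(\Theta^jx)^2$. By Lemma~\ref{lem:reduce}(II) and Cauchy--Schwarz,
\begin{equation}\label{eq:phi}
\|Bx\|_1\le\sqrt{\OPT\cdot\phi(x)}\qquad\text{for all }x\in H\cap K.
\end{equation}
As $B$ is injective on $H$, the form $\phi$ is positive definite on $H\cap K$. Choose $x_1,\dots,x_c\in H\cap K$ that are orthonormal with respect to $\phi$, and let $s_j=\sum_{l}(\Theta^jx_l)^2$. Then $\sum_j\nu_js_j=c$, so some $j$ has $s_j\ge c/\OPT$. For this $j$, the vector
\[
x=\frac1{s_j}\sum_{l=1}^c(\Theta^jx_l)\,x_l
\]
satisfies $\Theta^jx=1$ and $\phi(x)=1/s_j\le\OPT/c$. By \eqref{eq:phi}, $\|Bx\|_1\le\OPT/\sqrt c$.
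\end{proof}

\subsection{Polynomial time, $O(k^{3/4})$-approximation for an arbitrary matrix $A$}\label{sec:poly}

\begin{theorem}\label{thm:poly}
There is a deterministic algorithm that, given $A\in\R^{n\times d}$ and integers $k\ge1$ and $0\le t\le k$, runs in $\poly(nd)$ time and outputs $\wh A$ with $\rank(\wh A)\le k+t$, $\col(\wh A)\subseteq\col(A)$, and
\[
\|A-\wh A\|_1\lesssim\frac{k}{\sqrt{t+\sqrt k}}\cdot\OPT .
\]
\end{theorem}
\begin{proof}
Run Algorithm~\ref{alg:main}, after the preprocessing of Lemma~\ref{lem:condition}. The output has rank at most $\dim H\le k+t$, and its columns lie in $\col(A)$.

We have $t'=\max\{t,\lceil\sqrt k\rceil\}\le k$, so before the loop $\|B(I-\Pi_H)\|_{1,2}\le\sqrt{k/t'}\,\OPT$ by Lemma~\ref{lem:round}. Replacing $H$ by $H\cap x^\perp$ increases this quantity by at most $\|Bxx^\top\|_{1,2}=\|Bx\|_1$. The loop runs only if $t'=\lceil\sqrt k\rceil$. In that case, by Lemma~\ref{lem:peel}, the total increase is at most
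\[
\sum_{c=1}^{t'}\frac{\OPT}{\sqrt c}\le2\sqrt{t'}\,\OPT\lesssim\sqrt{k/t'}\,\OPT .
\]
By \eqref{eq:back}, the final error is $O(\sqrt k+k/\sqrt{t'})\OPT=O(k/\sqrt{t'})\OPT$. Finally, $t'\ge(t+\sqrt k)/2$.
\end{proof}

\subsection{Input sparsity time, $O(k^{3/4})$-approximation for an arbitrary matrix $A$}\label{sec:fast}

\begin{theorem}\label{thm:fast}
There is an algorithm that, given $A\in\R^{n\times d}$ and integers $k\ge1$ and $0\le t\le k$, runs in $O(\nnz(A))+(n+d)\poly(k)$ time and outputs $U\in\R^{n\times(k+t)}$ and $V\in\R^{(k+t)\times d}$ such that, with probability $9/10$,
\[
\|A-UV\|_1\lesssim\frac{k}{\sqrt{t+\sqrt k}}\cdot\OPT .
\]
In particular, the factor is $O(k^{3/4})$ for $t=0$, and $O(\sqrt{k/\eps})$ for $t=\lceil\eps k\rceil$ with $0<\eps\le1$.
\end{theorem}

We use the following lemma, which is proved in Section~\ref{sec:sample}.

\begin{lemma}\label{lem:coreset}
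Fix a constant $\gamma\in(0,1/2)$ and let $N=n+d$. In $O(\nnz(A))+N\poly(k)$ time one can compute a matrix $A'$ consisting of at most $N^\gamma\poly(k)$ distinct rescaled columns of $A$, such that with probability $0.99$:
\begin{enumerate}
\item[\rm(I)] $\OPT(A')\le250\OPT(A)$;
\item[\rm(II)] $\cost_A(F)\le8\cost_{A'}(F)+\OPT(A)$ for every subspace $F\subseteq\R^n$ with $\dim F\le2k$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Let $\alpha=k/\sqrt{t+\sqrt k}$. Apply Lemma~\ref{lem:coreset} to $A$ to get $A'$, and then to $A'^\top$ to get $A''$. Both dimensions of $A''$ are at most $N^\gamma\poly(k)$, and $\OPT(A'')\lesssim\OPT(A')\lesssim\OPT$ by (I). Run Theorem~\ref{thm:poly} on $A''$. For a small enough absolute constant $\gamma$, this takes $N\poly(k)$ time. The column span $F_1$ of its output has dimension at most $k+t\le2k$, and $\cost_{A''}(F_1)\lesssim\alpha\OPT$.

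By (II), $\cost_{A'^\top}(F_1)\lesssim\alpha\OPT$. So Fact~\ref{fac:reg}(II) gives, in factored form, a matrix of rank at most $k+t$ within $O(\alpha)\OPT$ of $A'^\top$. Its row span $F_2\subseteq\R^n$ has $\cost_{A'}(F_2)\lesssim\alpha\OPT$. By (II) again, $\cost_A(F_2)\lesssim\alpha\OPT$, and a second use of Fact~\ref{fac:reg}(II) gives $U$ and $V$.

Since $\nnz(A')\le\nnz(A)$, every step fits in the stated time. Each of the four randomized steps fails with probability at most $0.01$.
\end{proof}

\subsection{Rank-$\poly(k/\eps)$, $(1+\eps)$-approximation for an arbitrary matrix $A$}\label{sec:eps}

\begin{theorem}\label{thm:eps}
There is an algorithm that, given $A\in\R^{n\times d}$, $k\ge1$ and $\eps\in(0,1)$, runs in $\poly(nd/\eps)$ time and outputs $\wh A$ of rank $O(k^{7/2}/\eps^3)$ such that $\|A-\wh A\|_1\le(1+\eps)\OPT$ with probability $9/10$.
\end{theorem}
\begin{proof}
Theorem~\ref{thm:poly} with $t=k$ gives $L_0$ of rank at most $2k$ such that $R=A-L_0$ has norm $C=\|R\|_1\le\kappa\OPT$, for a known $\kappa=O(\sqrt k)$. We will approximate $R$ and then add $L_0$ back. Zero rows and columns of $R$ can be fitted exactly, so we may assume there are none. Put
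\[
p_i=\|R^i\|_1/C,\qquad q_j=\|R_j\|_1/C,\qquad P=\diag(p),\qquad\Lambda=6k\kappa/\eps,\qquad T=\lceil48k\Lambda\kappa^2/\eps^2\rceil .
\]
Then $T=O(k^{7/2}/\eps^3)$.

\medskip\noindent{\bf The algorithm.}
Start with $F_0=\{0\}$. For $s=1,\dots,T$, do the following.
\begin{enumerate}
\item Draw a column index $j_s$ from the distribution $q$.
\item Using \eqref{eq:dual}, find $g_s\perp F_{s-1}$ with $\|g_s\|_\infty\le1$ and $\langle g_s,R_{j_s}\rangle=\dist(R_{j_s},F_{s-1})$.
\item Set $F_s=F_{s-1}+\mathrm{span}(Pg_s)$.
\end{enumerate}
Finally, regress each column of $R$ onto $F_T$ and add $L_0$. The output has rank at most $T+2k$ and error $\cost_R(F_T)$.

\medskip\noindent{\bf A bounded comparison matrix.}
The matrix $L'=L^*-L_0$ has rank at most $3k$, and $\|R-L'\|_1\le\OPT$. Let $w$ be the weights of Corollary~\ref{cor:lewis} for $\col(L')$. First set to zero each column with $\|L'_j\|_1>2\|R_j\|_1$; this does not increase the error. Then set to zero each row with $w_i>\Lambda p_i$. These rows have $\sum p_i\le3k/\Lambda$. The resulting matrix $Y$ has rank at most $3k$, and
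\begin{equation}\label{eq:Y}
\|R-Y\|_1\le\OPT+3kC/\Lambda\le(1+\eps/2)\OPT,\qquad\|P^{-1/2}Y_j\|_2\le2\sqrt\Lambda\,Cq_j .
\end{equation}
The second bound follows from Corollary~\ref{cor:lewis}(II), since $1/p_i\le\Lambda/w_i$ on the remaining rows.

\medskip\noindent{\bf Orthogonality.}
Let $u_s=P^{1/2}g_s$, so that $\|u_s\|_2\le1$. For $s<s'$ we have $Pg_s\in F_{s'-1}$, and hence $\langle u_s,u_{s'}\rangle=\langle Pg_s,g_{s'}\rangle=0$. Let $\Pi$ be the orthogonal projector onto $\col(P^{-1/2}Y)$. Then $\sum_s\|\Pi u_s\|_2^2\le\tr\Pi\le3k$, so
\[
\frac1T\sum_{s=1}^T\|\Pi u_s\|_2\le\sqrt{3k/T}.
\]
By the choice of $g_s$ and \eqref{eq:Y},
\[
\dist(R_{j_s},F_{s-1})=\langle g_s,R_{j_s}-Y_{j_s}\rangle+\langle\Pi u_s,P^{-1/2}Y_{j_s}\rangle\le\|R_{j_s}-Y_{j_s}\|_1+2\sqrt\Lambda\,Cq_{j_s}\|\Pi u_s\|_2 .
\]
Divide by $q_{j_s}$ and take expectations. As $j_s$ is independent of $F_{s-1}$, this gives
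\[
\E[\cost_R(F_{s-1})]\le\|R-Y\|_1+2\sqrt\Lambda\,C\,\E[\|\Pi u_s\|_2].
\]
The subspaces are nested, so averaging over $s$ yields
\[
\E[\cost_R(F_T)]\le(1+\eps/2)\OPT+2C\sqrt{3k\Lambda/T}\le(1+\eps)\OPT .
\]
By Markov's inequality, the error is at most $(1+2\eps)\OPT$ with probability at least $\eps/3$. Take the best of $O(1/\eps)$ independent runs, and replace $\eps$ by $\eps/2$.
\end{proof}

\section{Column Sampling for $\ell_1$}\label{sec:sample}

This section proves Lemma~\ref{lem:coreset}. Section~\ref{sec:sens} computes the sampling probabilities, Section~\ref{sec:median} studies the median sketch, and Section~\ref{sec:uniform} finishes the proof. Constants here may depend on $\gamma$.

\subsection{Sampling probabilities}\label{sec:sens}

\begin{lemma}\label{lem:sens}
There is $S=N^{\gamma/4}\poly(k\log N)$ for which the following holds. In $O(\nnz(A))+N\poly(k)$ time one can compute a positive probability vector $\pi\in\R^d$ such that, with probability $0.998$,
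\[
\dist(A_j,F)\le S\pi_j\,(\cost_A(F)+\OPT)\qquad\text{for all $j$ and all subspaces $F$}.
\]
\end{lemma}
\begin{proof}
Compute $L_0=U_0V_0$ by Fact~\ref{fac:swz}, and let $R=A-L_0$. Apply Fact~\ref{fac:reg}(I) to $V_0^\top$ to get $\mu\in\R^d$. Let $\ell=\lceil4/\gamma\rceil$ and $\lambda=(1000d)^{1/\ell}$. Draw $g_1,\dots,g_\ell\in\R^n$ with independent standard Cauchy entries, and set
\[
c_j=\lambda\max_{a\in[\ell]}|\langle g_a,R_j\rangle|.
\]
This fits in the time bound, since $g_a^\top R=g_a^\top A-(g_a^\top U_0)V_0$. We have $\Pr[c_j<\|R_j\|_1]\le\lambda^{-\ell}=1/(1000d)$. By Fact~\ref{fac:cauchy}, $\|c\|_1\lesssim\lambda\log N\cdot\|R\|_1$ with probability $0.999$. So with probability at least $0.89$, this bound holds, $c_j\ge\|R_j\|_1$ for all $j$, and both subroutines succeed. Assume these events.

Fix $F$ and $j$. By \eqref{eq:dual}, some $g\perp F$ with $\|g\|_\infty\le1$ has $\dist((L_0)_j,F)=(g^\top L_0)_j$. The vector $g^\top L_0$ lies in the row space of $V_0$, so
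\[
\dist((L_0)_j,F)\le\mu_j\|g^\top L_0\|_1\le\mu_j\cost_{L_0}(F)\le\mu_j(\cost_A(F)+\|R\|_1).
\]
Hence $\dist(A_j,F)\le c_j+\mu_j(\cost_A(F)+\|R\|_1)$. Let $\pi$ be the average of $c/\|c\|_1$, $\mu/\|\mu\|_1$ and the uniform distribution, omitting $c$ or $\mu$ if it is zero. The claimed inequality follows from $\|\mu\|_1\le\poly(k)$ and $\|R\|_1\le\poly(k)\log N\cdot\OPT$.

Finally, average the vectors $\pi$ from three independent runs. This triples $S$ and lowers the failure probability to $0.11^3<0.002$.
\end{proof}

\subsection{The median sketch}\label{sec:median}

For $y\in\R^s$, let $\med(y)$ be the $\lceil s/2\rceil$-th smallest of $|y_1|,\dots,|y_s|$. For $G\in\R^{s\times n}$ and $M\in\R^{s\times2k}$, define
\[
h_j(G,M)=\min_{v\in\R^{2k}}\med(GA_j-Mv).
\]
The minimum is attained, because it is the least value among finitely many linear programs. The first lemma is a constant-factor form of the median embedding of \cite{bbbklw19}.

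\begin{lemma}\label{lem:median}
There is $s=O(k+\log d)$ for which the following holds. Let $U\in\R^{n\times2k}$ and $F=\col(U)$, and let $G\in\R^{s\times n}$ have independent standard Cauchy entries. With probability at least $1/2$,
\begin{equation}\label{eq:faithful}
\tfrac12\dist(A_j,F)\le h_j(G,GU)\le2\dist(A_j,F)\qquad\text{for all }j\in[d].
\end{equation}
\end{lemma}
\begin{proof}
Fix $j$ and let $Y=F+\mathrm{span}(A_j)$. Consider the slabs $\{g:|\langle g,y\rangle|\le\tau\}$ with $y\in Y$ and $\tau\ge0$. Each is an intersection of two halfspaces with normals in $Y$, so this family has VC dimension $O(k)$. By Fact~\ref{fac:vc}, with probability $1-1/(2d)$ the rows of $G$ estimate the probability of every slab within $1/10$.

A standard Cauchy variable $\xi$ has $\Pr[|\xi|\le1/2]<0.3$ and $\Pr[|\xi|\le2]>0.7$. It follows that $\frac12\|y\|_1\le\med(Gy)\le2\|y\|_1$ for all $y\in Y$. Take $y=A_j-Uv$, minimize over $v$, and apply a union bound over $j$.
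\end{proof}

\begin{lemma}\label{lem:count}
Fix $G$ and $\pi$. As $M\in\R^{s\times2k}$ and $\tau\ge0$ vary, the number of distinct sets
\[
J_G(M,\tau)=\{j\in[d]:h_j(G,M)>\tau\pi_j\}
\]
is at most $\exp(\poly(k\log N))$.
\end{lemma}
\begin{proof}
Fix $j$, and write the $2s$ inequalities $\pm(GA_j-Mv)_i\le\tau\pi_j$ as a system $\Gamma v\le b$. Whether $h_j(G,M)\le\tau\pi_j$ depends only on which subsystems are feasible.

By Farkas' lemma, a subsystem is infeasible exactly when some minimal linearly dependent set of its rows of $\Gamma$ has a dependency $y\ge0$ with $\langle y,b\rangle<0$. The signs of the minors of $[\Gamma\mid b]$ determine the minimal dependent sets. By Cramer's rule, they also determine the signs of the entries of $y$ and of $\langle y,b\rangle$, up to a common flip. So these signs determine whether $j\in J_G(M,\tau)$.

Over all $j$, there are at most $d(4s+2)^{2k+1}$ minors. Each is a polynomial of degree at most $2k+1$ in the $2ks+1$ variables $(M,\tau)$. The claim follows from Fact~\ref{fac:warren}.
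\end{proof}

\subsection{Preserving all subspaces}\label{sec:uniform}

\begin{proof}[Proof of Lemma~\ref{lem:coreset}]
Condition on the success of Lemma~\ref{lem:sens}. Draw $m$ independent indices from $\pi$, and let $\wh\pi$ be their empirical distribution. Let $A'$ have a column $(\wh\pi_j/\pi_j)A_j$ for each $j$ with $\wh\pi_j>0$. Since $\E[\cost_{A'}(\col(L^*))]=\OPT$, part (I) holds with probability $0.996$ by Markov's inequality.

Call $G$ \emph{accurate} for the sample if $\wh\pi(J)\ge\pi(J)-1/(8S)$ for all sets $J=J_G(M,\tau)$. By Hoeffding's inequality and Lemma~\ref{lem:count}, we can choose
\[
m=S^2\poly(k\log N)\le N^\gamma\poly(k)
\]
so that each fixed $G$ is accurate with probability at least $0.999$. By Fubini's theorem and Markov's inequality, with probability $0.996$ the sample has this property: a random Cauchy matrix $G$ is accurate for it with probability at least $3/4$. Fix such a sample.

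Now let $F=\col(U)$ for any $U\in\R^{n\times2k}$. Since $3/4+1/2>1$, Lemma~\ref{lem:median} shows that some accurate $G$ satisfies \eqref{eq:faithful}. Write $h_j=h_j(G,GU)$ and $J_\tau=J_G(GU,\tau)$. By Lemma~\ref{lem:sens}, every ratio $h_j/\pi_j$ is at most $\tau_0=2S(\cost_A(F)+\OPT)$. Therefore
\begin{align*}
\tfrac12\cost_A(F)&\le\sum_jh_j=\int_0^{\tau_0}\pi(J_\tau)\,\mathrm d\tau &&\text{by \eqref{eq:faithful}}\\
&\le\int_0^{\tau_0}\wh\pi(J_\tau)\,\mathrm d\tau+\frac{\tau_0}{8S}=\sum_j\frac{\wh\pi_j}{\pi_j}h_j+\frac{\tau_0}{8S}&&\text{by accuracy}\\
&\le2\cost_{A'}(F)+\tfrac14(\cost_A(F)+\OPT)&&\text{by \eqref{eq:faithful}.}
\end{align*}
Rearranging gives (II). The total failure probability is at most $0.002+0.004+0.004=0.01$.
\end{proof}

\section{Hardness Results}\label{sec:hard}

Section~\ref{sec:span} gives an unconditional bound for solutions in the column span. Section~\ref{sec:planted} gives a reduction that applies to all algorithms with output rank $k$.

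\subsection{Hard instance for the column span}\label{sec:span}

As in \cite{swz17}, the instance joins a rank-$k$ block to an identity matrix. We use DeVore's incoherent vectors \cite{d07} in place of Gaussian vectors.

\begin{theorem}\label{thm:span}
Let $D\ge1$ be an integer, let $p\ge16D$ be a prime, and let $k=p^2$. There is a matrix $A$ such that every $\wh A$ with $\col(\wh A)\subseteq\col(A)$ and $\rank(\wh A)<k^{D/2}$ has
\[
\|A-\wh A\|_1>\frac{\sqrt k}{16D}\cdot\OPT .
\]
\end{theorem}
\begin{proof}
There are $d=p^{D+1}$ polynomials of degree at most $D$ over $\mathbb F_p$. For each, take the indicator vector of its graph in $\mathbb F_p^2$, scaled by $p^{-1/2}$. This gives unit vectors $V_1,\dots,V_d\in\R^k$ with $|\langle V_i,V_j\rangle|\le D/p$ for $i\ne j$. Let
\[
A=\begin{bmatrix}pV\\ I_d\end{bmatrix}.
\]
Fitting only the top block shows $\OPT\le d$. Put $\beta=p/(16D)\ge1$, and suppose $\wh A=AX$ has error at most $\beta d$. Note that $\rank(X)=\rank(\wh A)$.

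The set $J$ of columns with error at most $2\beta$ has size at least $d/2$. For $j\in J$, the bottom block gives $\|X_j\|_1\le1+2\beta\le3\beta$. The top block gives $\|V_j-VX_j\|_2\le2\beta/p\le1/8$. Hence
\[
\frac78\le\langle V_j,VX_j\rangle\le X_{j,j}+\frac Dp\cdot3\beta=X_{j,j}+\frac3{16},
\]
and so $X_{j,j}\ge1/2$. The principal submatrix of $X$ on $J$ thus has trace at least $d/4$. Its eigenvalues have modulus at most its largest column $\ell_1$-norm, which is at most $3\beta\le p/4$. So it has at least $d/p=k^{D/2}$ nonzero eigenvalues, and $\rank(\wh A)\ge k^{D/2}$.
\end{proof}

\subsection{Reduction from planted sparse vectors}\label{sec:planted}

The link between low rank approximation and norm ratios on subspaces is known \cite{bbbklw19,b26}. We record an exact form of it, in which the ratio appears squared. We use the theorem of Krein, Krasnosel'skii and Milman \cite{kkm48}: if $Y$ and $F$ are subspaces of a finite-dimensional normed space and $\dim Y>\dim F$, then some unit vector of $Y$ is at distance one from $F$.

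\begin{theorem}\label{thm:ratio}
Let $Y\subseteq\R^n$ be a subspace of dimension $k+1$. Then
\[
\OPT(\Pi_Y)=\min_{y\in Y\setminus\{0\}}\frac{\|y\|_1^2}{\|y\|_2^2}.
\]
\end{theorem}
\begin{proof}
Call the right side $\rho$. For $y\in Y$ with $\|y\|_2=1$, the matrix $\Pi_Y-yy^\top$ has rank $k$ and error $\|y\|_1^2$. So $\OPT(\Pi_Y)\le\rho$.

Conversely, let $\rank(L)\le k$. Choose $y\in Y$ with $\|y\|_1=\dist(y,\col(L))=1$. By \eqref{eq:dual}, some $g\perp\col(L)$ has $\|g\|_\infty\le1$ and $\langle g,y\rangle=1$. Then $z=\Pi_Yg$ lies in $Y$ and has $\langle z,y\rangle=1$. Therefore
\[
\|\Pi_Y-L\|_1\ge\|g^\top(\Pi_Y-L)\|_1=\|z\|_1\|y\|_1\ge\rho\|z\|_2\|y\|_2\ge\rho .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:planted}
Fix $\gamma\in(0,1/2)$. Suppose a polynomial time algorithm with output rank $k$ has factor $O(k^{1/2-\gamma})$. Then in polynomial time one can distinguish, with high probability, a uniformly random subspace of $\R^n$ of dimension $\lfloor n/2\rfloor$ from any subspace of that dimension that contains a nonzero vector with at most $n^{(1+\gamma)/2}$ nonzero entries.
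\end{corollary}
\begin{proof}
Run the algorithm on $\Pi_Y$ with $k=\dim Y-1$, and apply Theorem~\ref{thm:ratio}. By Kashin's theorem \cite{k77}, a random $Y$ satisfies $\|y\|_1\gtrsim\sqrt n\|y\|_2$ for all $y\in Y$, with probability $1-o(1)$. In that case every solution has error $\Omega(n)$. If $Y$ contains a sparse vector as stated, the optimum is at most $n^{(1+\gamma)/2}$, and the algorithm's error is $O(n^{1-\gamma/2})$.
\end{proof}

This detection problem is conjectured to be hard when the planted vector has Gaussian nonzero entries, and low-degree lower bounds support the conjecture \cite{mw25}. Corollary~\ref{cor:planted} is thus average-case evidence and not an NP-hardness result.

\end{document}
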